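\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsfonts,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}
\def\IP{{\mathbb P}}
\def\IE{{\mathbb E}}
\def\IR{{\mathbb R}}
\def\IZ{{\mathbb Z}}
\def\IL{{\mathbb L}}
\def\cA{{\cal A}}
\def\cB{{\cal B}}
\def\cF{{\cal F}}
\def\cP{{\cal P}}
\def\cR{{\cal R}}
\def\ve{\varepsilon}
\def\wt{\widetilde}
\def\wh{\widehat}
\def\ov{\overline}
\def\Var{{\rm Var}}
\def\vol{{\rm vol}}
\def\dist{{\rm dist}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{center}
{\bf GIANT NODAL DOMAINS OF RANDOM WAVES \\ ON CLOSED MANIFOLDS}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We consider random spherical harmonics, as well as monochromatic and band-limited random waves on an arbitrary closed Riemannian manifold, in dimension $d\ge3$. We prove that, with probability tending to one as the frequency $\lambda$ grows, one positive and one negative nodal domain each occupy a fixed fraction of the manifold, and even of every ball of radius $(\log\lambda)^C/\lambda$. On the sphere these two domains are separated by a single nodal hypersurface. Its area is at least of order $\lambda$, and when $d=3$ its genus is of order $\lambda^3$. This establishes the existence of the giant components seen in simulations of Barnett and predicted by Sarnak. Their uniqueness remains open.
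\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

The purpose of this article is to show that random Laplace eigenfunctions in dimension $d\ge3$ have nodal domains of macroscopic volume. By the work of Nazarov and Sodin \cite{NS}, a random wave of frequency $\lambda$ on a closed manifold has of the order of $\lambda^d$ nodal domains, and most of them have the size of a wavelength. Sarnak and Wigman \cite{SW} proved that the topology of the nodal components has a limit law. These results describe the small components. Three-dimensional simulations by Barnett indicate that most of the volume belongs instead to two giant domains, separated by one surface of very large genus. The problem of proving that such components exist was brought forward by Sarnak, see \cite{SW}, \cite{BMW}, \cite{DRRV}.

\medskip
The rigorous results in the literature mostly concern the stationary fields on $\IR^d$ which arise as local limits. In the plane the excursion sets above positive levels have bounded components, cf.~\cite{MRV}. For $d\ge3$, Duminil-Copin, Rivera, Rodriguez and Vanneuville \cite{DRRV} constructed unbounded nodal hypersurfaces for fields with positive and rapidly decaying correlations. Rivera \cite{Riv} deduced the same for the monochromatic wave in sufficiently high dimension. The correlations of random eigenfunctions are neither positive nor integrable. Moreover, percolation of the local limit does not by itself produce a giant domain on a manifold. It shows that a positive fraction of the points lie in domains which are large compared with a wavelength, but not that these domains join up.

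\medskip
We turn to the precise setting. Let $M$ be a closed connected smooth Riemannian manifold of dimension $d$, and $(\varphi_j)$ an orthonormal basis of real eigenfunctions, $\Delta\varphi_j=-\lambda_j^2\varphi_j$. The random wave with frequency $\lambda$ and window $\eta=\eta(\lambda)\le\lambda$ is
\begin{equation}\label{0.1}
f_\lambda=\Big(\frac{\vol(M)}{N_\lambda}\Big)^{1/2}\sum_{\lambda-\eta<\lambda_j\le\lambda}X_j\,\varphi_j ,
\end{equation}
where the $X_j$ are independent standard normal variables and $N_\lambda$ is the number of terms. We treat the following cases:
\begin{equation}\label{0.2}
\begin{array}{rl}
{\rm i)}&\mbox{$M$ is the round sphere and the sum runs over the eigenspace of $\lambda^2$,}\\[0.5ex]
{\rm ii)}&\mbox{$M$ is arbitrary, $\eta\to\infty$, and $\eta/\lambda$ converges, possibly to $0$,}\\[0.5ex]
{\rm iii)}&\mbox{$M$ has no self-focal point and $\eta=1$.}
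\end{array}
\end{equation}
A point is self-focal when the initial directions of the geodesic loops at this point have positive measure. We write $b_1$ for the first Betti number with coefficients in $\IZ/2\IZ$. Our main result is

\begin{theorem}\label{theo0.1} $(d\ge3)$

\medskip
In each of the cases {\rm (\ref{0.2})} there are $u_0,a,\rho>0$ such that for large $\lambda$ and $1\le t\le\lambda^\rho$, the following holds with probability at least $1-\lambda^d\exp\{-t^\rho\}$. There are connected components $\Omega^+$ of $\{f_\lambda>u_0\}$ and $\Omega^-$ of $\{f_\lambda<-u_0\}$ with
\begin{equation}\label{0.3}
\vol(\Omega^\pm\cap B)\ge a\,\vol(B),\ \mbox{for every ball $B\subseteq M$ of radius at least $t/\lambda$}.
\end{equation}
They are separated by a union $\Sigma$ of at most $b_1(M)+1$ components of $\{f_\lambda=0\}$, and
\begin{equation}\label{0.4}
{\rm area}(\Sigma)\ge a\lambda,\quad\mbox{and when $d=3$,}\quad b_1(\Sigma)\ge a\lambda^3 .
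\end{equation}
\end{theorem}

With $t=\lambda^\rho$ we see that the absence of giant nodal domains has stretched exponentially small probability. With $t=(\log\lambda)^{2/\rho}$ we obtain the statement of the abstract. The theorem does not exclude further giant domains, cf.~Remark \ref{rem6.1} 1). Other ensembles are discussed in Remark \ref{rem6.1} 2).

\medskip
Let us comment on the proof. Its backbone is the renormalization method of Sidoravicius and Sznitman \cite{SS}. A large-scale event is witnessed by a binary tree of well-separated local events. One counts the trees, and in a separate step uses sprinkling to bound the probability attached to a given tree. We apply this principle three times: to find crossings of elongated rectangles without the FKG inequality, to assemble these crossings into planar nets, and to connect the nets across $M$. The probabilistic step is a Gaussian inequality, Proposition \ref{prop2.2}. It only asks for an upper bound on the covariance in the sense of quadratic forms. This is what allows arbitrary manifolds and narrow windows, where the Weyl law does not give polynomial decay of correlations.

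\medskip
To start the renormalization at a positive level, we construct in the local limit a random two-dimensional sheet of small height $\delta$. We couple two copies of the field so that their sum is at least $c\,\delta$ everywhere on this sheet. Planar duality then produces long curves above a level of order $\delta$. At scale $R$ we take $\delta$ to be a large multiple of $(\log R)^{-1/2}$. The gain then exceeds the width of the threshold window, while a local change of the sheet moves the field on it by a bounded amount.

\medskip
Several other steps adapt known ideas. Proposition \ref{prop2.2} combines the sprinkled decoupling of Muirhead \cite{Mui} with the Gaussian H\"older inequality of \cite{CDP}, and has a stochastic proof in the style of \cite{Leh}. Proposition \ref{prop4.1} uses the hypercontractive method of Talagrand \cite{Tal} and Chatterjee \cite{Cha}, applied to threshold heights as in \cite{MRV}, with an average over translations as in \cite{BKS}, \cite{BR}. The idea that crossings must be impossibly long when elongated rectangles are not crossed is due to Bollob\'as and Riordan \cite{BR}. Lemma \ref{lem5.2} is a counting argument of Burton--Keane type \cite{BK}, in which Cameron--Martin shifts replace finite energy, as in \cite{Sev}.

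\medskip
The article is organized as follows. Section 1 collects notation and the facts about random waves that we need. Section 2 sets up the renormalization. Sections 3 to 5 deal with the local limit: we construct the sheet, find crossings on it, and build and glue the nets. The outcome is Proposition \ref{prop5.3}. Theorem \ref{theo0.1} is proved in Section 6.

\medskip
Concerning constants, $c,c'$ are positive, may change at each occurrence, and depend only on $M$ and the ensemble. Numbered constants keep their value. Any further dependence is displayed, as in $c(A)$.

\section{Notation and some facts about random waves}

Balls $B(x,r)$ are closed, and a curve is a continuous image of a compact interval. The space $C(D)$ carries the supremum norm, and distances between functions, as well as Lipschitz constants of functionals, refer to this norm. The letter $\mu$ stands for a finitely supported signed measure, $\|\mu\|$ for its total variation, and $\langle\mu,f\rangle$ for $\int f\,d\mu$. Where measurability is not evident, upper bounds refer to outer probability.

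\medskip
We set $\dist_\lambda=\lambda\,\dist$ on $M$. A frame at $x\in M$ is a linear isometry $e:\IR^d\to T_xM$, and
\[
f_{\lambda,e}(X)=f_\lambda\big(\exp_x(eX/\lambda)\big),\quad X\in\IR^d .
\]
Let $K_\lambda$ be the covariance of $f_\lambda$. Apart from the fact that $f_\lambda$ is a finite Gaussian combination of smooth functions, we use only two properties. They involve numbers $\beta\in(0,\frac12]$ and $p\ge1$.
\begin{equation}\label{1.1}
\parbox{0.87\textwidth}{Along any sequence of frames, $f_{\lambda,e}$ converges in law, locally uniformly, to a centered $C^1$ Gaussian field $F$ on $\IR^d$ with covariance $K(|X-X'|)$, where $K(0)=1$ and $|K(r)|\le c(1+r)^{-\beta}$.}
\end{equation}
\begin{equation}\label{1.2}
\parbox{0.87\textwidth}{There are kernels $\wt K_\lambda$ such that $\wt K_\lambda-K_\lambda$ is positive semi-definite, $|\wt K_\lambda|\le c(1+\dist_\lambda)^{-\beta}$ on $\{\dist_\lambda\le\lambda^\beta\}$, and $\wt K_\lambda-pK(\dist_\lambda)\to0$ uniformly on $\{\dist_\lambda\le r\}$, for each $r$.}
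\end{equation}
Since the fields are Gaussian, (\ref{1.1}) implies that $K_\lambda-K(\dist_\lambda)\to0$ uniformly on $\{\dist_\lambda\le r\}$.

\medskip
Let us check these properties in the cases (\ref{0.2}). Denote by $J(|X|)$ the Fourier transform of the uniform probability on the unit sphere of $\IR^d$, so that $|J(r)|\le c(1+r)^{-1}$. In case i), $K_\lambda$ is a normalized Gegenbauer polynomial. It converges to $J$ on the scale $1/\lambda$, and is bounded by $c(1+\dist_\lambda)^{-(d-1)/2}$ when $\dist\le\pi/2$, see Theorems 8.1.1 and 7.32.2 of \cite{Sze}. We take $\wt K_\lambda=K_\lambda$.

In the other cases we use the pointwise Weyl law and its smoothed version, cf.~\cite{Hor}, \cite{CH}. Let $\chi$ be a Schwartz function whose Fourier transform is supported close enough to $0$. Uniformly over $s\ge1$ and over $x,y$ with $r=\dist(x,y)$ small,
\begin{align}
\sum_{\lambda_j\le s}\varphi_j(x)\varphi_j(y)&=c_d\int_0^s v^{d-1}J(vr)\,dv+O(s^{d-1}),\label{1.3}\\
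\sum_j\chi(s-\lambda_j)\varphi_j(x)\varphi_j(y)&=c_d\,s^{d-1}\Big(J(sr)\int\chi+O(r+s^{-1})\Big).\label{1.4}
\end{align}
Without self-focal points the remainder in (\ref{1.3}) is $o(s^{d-1})$ as $s\to\infty$ and $r\to0$, cf.~\cite{CH}. Thus near the diagonal $K_\lambda$ is, up to $o(1)$, the average of $J(vr)$ over $v\in[\lambda-\eta,\lambda]$ with weight $v^{d-1}$. If $\eta/\lambda$ has a positive limit, the error is $O(1/\lambda)$ and we take $\wt K_\lambda=K_\lambda$. If $\eta=o(\lambda)$, then $K=J$. We choose $\chi\ge1_{[-1,1]}$ and set
\[
\wt K_\lambda(x,y)=\frac{\vol(M)}{N_\lambda}\sum_j\Big(\int_{\lambda-\eta}^\lambda\chi(s-\lambda_j)\,ds\Big)\varphi_j(x)\varphi_j(y).
\]
The integral is non-negative, and at least $1$ for $\lambda_j$ in the window. So (\ref{1.4}) gives (\ref{1.2}) with $p=\int\chi$ and $\beta=\frac12$. In all cases the variance of $(\lambda^{-2}\Delta)^kf_\lambda(x)$ is at most $K_\lambda(x,x)$ for every $k$. Interior elliptic estimates then give the tightness needed for (\ref{1.1}).

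\medskip
We will use without further mention that the supremum of $|F|+|\nabla F|$ over a unit ball has a Gaussian tail, by the Borell--TIS inequality.

\medskip
We close with an estimate on shifts. Let $\gamma$ be a centered continuous Gaussian field on a compact set $D$, and $\Phi$ a Lipschitz functional on $C(D)$. For $q$ in the Cameron--Martin space of $\gamma$ we set $I(\Phi,q)=\frac{d}{dt}\IE[\Phi(\gamma+tq)]\big|_{t=0}$. By the Cameron--Martin formula this derivative exists, and
\begin{equation}\label{1.5}
\mbox{$I(\Phi,q)$ is linear in $q$, with $|I(\Phi,q)|\le{\rm Lip}(\Phi)\,\|q\|_\infty$}.
\end{equation}
If $\langle\mu,q\rangle^2\le\Var\langle\mu,\gamma\rangle$ for all $\mu$, then $q$ has Cameron--Martin norm at most $1$. On an enlarged space there is then a standard normal variable $Z$ which is independent of $\gamma-Zq$.

\begin{lemma}\label{lem1.1}
Let $q$ and $Z$ be as above, with $q\ge0$, and let $\Phi$ be non-decreasing. For $H,k\ge0$, both
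\[
\IE[\Phi(\gamma+Hq)-\Phi(\gamma);\,Z\le k]\quad\mbox{and}\quad\IE[\Phi(\gamma)-\Phi(\gamma-Hq);\,Z\ge-k]
\]
are at most $He^{(H+k)^2/2}\,I(\Phi,q)$.
\end{lemma}

\begin{proof}
Let $\phi(t)=\Phi(\gamma-Zq+tq)$, and let $n$ be the standard normal density. Then $I(\Phi,q)=\IE\int\phi'(t)n(t)\,dt$, and the first expectation equals $\IE\int\phi'(t)\,\IP[t-H\le Z\le t\wedge k]\,dt$. The last probability is at most $Hn(t)$ for $t\le0$, at most $Hn(0)$ for $0\le t\le H+k$, and vanishes for larger $t$. Since $\phi'\ge0$, the first bound follows. The second is symmetric.
\end{proof}

\section{The renormalization scheme}

In this section the underlying space is either $\IR^2$ or $(M,\dist_\lambda)$. In the second case $\lambda$ is large and all scales are at most $\lambda^\beta$, so that the balls we meet are nearly Euclidean. We fix an integer $\ell_0\ge1000$ with $\ell_0^\beta\ge4$. Given $L_0\ge1$, we set
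\begin{equation}\label{2.1}
L_n=L_0\,\ell_0^n,\quad n\ge0 .
\end{equation}
Let $\IL_n$ be a maximal $L_n$-separated set. In the plane we take $\IL_n=L_n\IZ^2$. A label of level $n$ is a pair $m=(n,z)$ with $z\in\IL_n$, and its domain is $D_m=B(z,10L_n)$. By a {\it tree} we mean a finite rooted tree of labels, in which each label $(n,z)$ either is a leaf or has two children $(n-1,z_1)$, $(n-1,z_2)$ with
\begin{equation}\label{2.2}
z_1,z_2\in B(z,4L_n),\qquad\dist(z_1,z_2)\ge L_n/20 .
\end{equation}
A tree is {\it complete} when all its leaves have level $0$. The trees in \cite{SS} are complete, but we will also need the others.

\begin{lemma}\label{lem2.1}
There is a constant $c_0\ge1$ such that a ball of radius $4L_{n+1}$ contains at most $c_0$ points of $\IL_n$, and at most $c_0^{k-1}$ trees with $k$ leaves have a given root. For every leaf $m$ of a tree,
\begin{equation}\label{2.3}
\sum_{{\rm leaves}\ m'\ne m}\dist(D_m,D_{m'})^{-\beta}\le c\,L_0^{-\beta},
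\end{equation}
and each of these distances is at least $L_0$.
\end{lemma}

\begin{proof}
A volume bound shows that there are at most $c\,\ell_0^d$ choices for each child. A tree with $k$ leaves has $k-1$ internal vertices and one of at most $4^{k-1}$ shapes. This gives $c_0$. The domains of the children of a label of level $n$ lie in its own domain, at mutual distance at least $L_n/40$. At most $2^{n-1}$ leaves $m'$ have their last common ancestor with $m$ at level $n$. The sum is thus at most $\sum_{n\ge1}2^{n-1}(L_n/40)^{-\beta}\le cL_0^{-\beta}$.
\end{proof}

From now on we write
\begin{equation}\label{2.4}
\alpha=(1000\,c_0)^{-2}.
\end{equation}
The next proposition is the probabilistic half of the scheme. The parameter $\tau$ is the amount of sprinkling.

\begin{proposition}\label{prop2.2}
Let $\gamma$ be a centered continuous Gaussian field on the union of disjoint compact sets $D_1,\dots,D_k$. Let $p\ge1$ and $\kappa\ge0$ be such that, whenever $\mu_j$ is supported in $D_j$,
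\begin{equation}\label{2.5}
\Var\Big(\sum_j\langle\mu_j,\gamma\rangle\Big)\le p\sum_j\Var\langle\mu_j,\gamma\rangle+\kappa\sum_j\|\mu_j\|^2 .
\end{equation}
Let $W_1,\dots,W_k$ be independent of each other and of $\gamma$. Let $\Phi_j=\Phi_j(W_j,\gamma|_{D_j})\ge0$ be $1$-Lipschitz in the second argument. If $\tau>0$ satisfies
\begin{equation}\label{2.6}
\kappa(\log\alpha)^2\le\tau^2\quad\mbox{and}\quad\IP[\Phi_j<\tau]\le\alpha^p\ \mbox{for all $j$},
\end{equation}
then $\IP[\Phi_1=\dots=\Phi_k=0]\le(4\alpha)^k$.
\end{proposition}

\begin{proof}
Set $\Psi_j=|\log\alpha|\,(1-\Phi_j/\tau)_+$. Then $\IE[e^{p\Psi_j}]\le2$, and the probability in question is at most $\alpha^k\,\IE[e^{\sum\Psi_j}]$. It suffices to show that
\begin{equation}\label{2.7}
\IE\big[e^{\sum_j\Psi_j}\big]\le e^{k/2}\prod_j\IE\big[e^{p\Psi_j}\big]^{1/p}.
\end{equation}
By independence and Jensen's inequality we may freeze the $W_j$. We only use that the $\Psi_j$ are bounded and Lipschitz with constant $|\log\alpha|/\tau$. This is preserved when we interpolate $\gamma$ from a finite set with a partition of unity, and then mollify. So we may assume that the $D_j$ are finite and the $\Psi_j$ smooth.

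Let $(B_t)_{t\le1}$ be a Brownian motion with $B_1=\gamma$, and $M^j_t$ the conditional expectation of $e^{p\Psi_j}$ at time $t$. As a function of $B_t$, the quantity $p^{-1}\log M^j_t$ depends only on the coordinates in $D_j$, and has Lipschitz constant at most $|\log\alpha|/\tau$. Its gradient $\mu^j_t$ is therefore supported in $D_j$, with $\kappa\|\mu^j_t\|^2\le1$. Write $V(\mu)=\Var\langle\mu,\gamma\rangle$ and $\mu_t=\sum_j\mu^j_t$. It\^o's formula and (\ref{2.5}) give
\begin{align*}
\sum_j\big(\Psi_j-p^{-1}\log M^j_0\big)&=\int_0^1\langle\mu_t,dB_t\rangle-\frac p2\int_0^1\sum_jV(\mu^j_t)\,dt\\
&\le\int_0^1\langle\mu_t,dB_t\rangle-\frac12\int_0^1V(\mu_t)\,dt+\frac k2 .
\end{align*}
We exponentiate and take expectations to obtain (\ref{2.7}).
\end{proof}

In all applications $\Phi_j$ is the distance from a random function to a fixed set of functions. By (\ref{2.3}),
\begin{equation}\label{2.8}
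\parbox{0.87\textwidth}{if the covariance of $\gamma$ is bounded in absolute value by $c(1+\dist)^{-\beta}$, then (\ref{2.5}) holds for the domains of any leaves of a tree, with $p=1$ and $\kappa=c'L_0^{-\beta}$.}
\end{equation}

It remains to relate trees to connectivity. Suppose that some labels of level $0$ are declared bad. Let $\cB_0$ be the union of the balls $B(z,L_0)$ with $(0,z)$ bad, and
\begin{equation}\label{2.9}
\cB_n=\{x\in\cB_{n-1};\ L_n/10\le\dist(x,x')\le L_n\ \mbox{for some $x'\in\cB_{n-1}$}\},\quad n\ge1 .
\end{equation}

\begin{lemma}\label{lem2.3} ~

{\rm i)} If $x\in\cB_n$, there is a complete tree with only bad leaves, whose root $(n,z)$ satisfies $\dist(x,z)\le L_n$.

{\rm ii)} Given a curve avoiding $\cB_N$, there is a curve avoiding $\cB_0$ in its $2L_N$-neighborhood, whose endpoints are within $2L_N$ of the original ones. An endpoint $x$ can be kept fixed if $\dist(x,\cB_n)>L_{n+1}$ for all $n<N$.
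\end{lemma}

\begin{proof}
Claim i) follows by induction. One joins the trees attached to the points $x,x'$ of (\ref{2.9}) at a point of $\IL_n\cap B(x,L_n)$.

For ii) we use the usual detour argument. Consider a curve avoiding $\cB_n$, and a maximal $L_n/10$-separated subset $\{x_j\}$ of its intersection with $\cB_{n-1}$. Since $x_j\notin\cB_n$, each point of $\cB_{n-1}$ is at distance less than $L_n/10$ or more than $L_n$ from $x_j$. The balls $B(x_j,L_n/3)$ are thus disjoint, they cover the intersection, and their boundary spheres avoid $\cB_{n-1}$. These spheres are connected. For each ball in turn, we replace the part of the curve between its first and last visit by a curve on the sphere. An endpoint moves only if it lies in a ball. The new curve avoids $\cB_{n-1}$, and all displacements are at most $L_n$. We apply this for $n=N,\dots,1$.
\end{proof}

\section{A random sheet}

In Sections 3 to 5 we work with the field $F$ of (\ref{1.1}). We write points of $\IR^d$ as $(x,z)\in\IR^2\times\IR^{d-2}$, and $B(x,r)$ denotes a planar disc. We set $w(x)=(1+|x|)^{-3}$. By lattice symmetries we mean the maps generated by the translations of $\IZ^2$ and the rotation by $\pi/2$. The main result of this section is Proposition \ref{prop3.2}.

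\medskip
We begin with an algebraic construction. The type of a site $v\in(\frac12\IZ)^2$ is its number of non-integer coordinates. We attach to $v$ a rectangle centered at $v$, with half-sides $(0.3,0.3)$, $(0.3,0.15)$ or $(0.4,0.4)$ for types $0$, $1$, $2$ respectively. For type $1$ the long side is parallel to the edge of $\IZ^2$ containing $v$. Rectangles of the same type are disjoint, and the interiors of all rectangles cover the plane. So there are smooth functions $b_v\ge0$, supported in these rectangles and permuted by the lattice symmetries, with $\sum_vb_v^2=1$.

We write $v'\prec v$ when $v'$ has lower type than $v$ and $|v-v'|\le2$. An {\it index} at $v$ is a pair $i=(v,\sigma)$, where $\sigma=(\sigma_{v'})_{v'\prec v}$ is a family of signs. We set
\[
b_i=b_v,\qquad a_i=-b_v\sum_{v'\prec v}\sigma_{v'}b_{v'} .
\]
Suppose that each index carries a sign $\ve_i$. By induction on the type we define the {\it active} index $i(v)=(v,(\ve_{v'})_{v'\prec v})$ at $v$, and the sign $\ve_v=\ve_{i(v)}$. Let $y=\sum_v\ve_vb_v$. Then $|y|\le2$, and
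\begin{equation}\label{3.1}
\sum_v\ve_v\big(a_{i(v)}+y\,b_{i(v)}\big)=y^2-\sum_{v'\prec v}\ve_v\ve_{v'}b_vb_{v'}=y^2-\frac{y^2-1}2\ge\frac12 .
\end{equation}

Next we realize $a_i$ and $b_i$, up to a small error, as values and normal derivatives of Cameron--Martin functions. Let $\ov a_i,\ov b_i$ be their convolutions with a radial Schwartz approximate identity whose Fourier transform is supported in $\{|k|<\Lambda\}$. We fix $\Lambda$ so large that
\begin{equation}\label{3.2}
\sum_i\big(|\ov a_i-a_i|+2|\ov b_i-b_i|\big)\le\frac1{10}\quad\mbox{on $\IR^2$}.
\end{equation}
The spectral measure $\nu$ of $F$ is rotation invariant and is not concentrated at $0$. Multiplying $\dist_\lambda$ by a constant dilates $F$, and preserves (\ref{1.1}), (\ref{1.2}) with a smaller $\beta$. We may thus assume that $\nu$ charges a shell $\{2\Lambda\le|\cdot|\le\Lambda'\}$. Let $\pi$ be the law of the radius under $\nu$ conditioned on this shell.

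We define a measure $\nu_0$ on pairs $(k,\omega)\in\IR^2\times\IR^{d-2}$. The variable $k$ has Lebesgue measure on $\{|k|\le\Lambda\}$. Given $k$, the variable $\omega$ is uniform on the sphere of radius $(s^2-|k|^2)^{1/2}$, where $s$ has law $\pi$. Under the uniform law on the sphere of radius $s$ in $\IR^d$, the first two coordinates have density $c\,s^{-2}(1-|k|^2/s^2)^{(d-4)/2}$. Hence $\nu\ge c\,\nu_0$.

For real functions $a(x)=\int e^{ik\cdot x}\,\wh a(k)\,dk$ and $b$, with $\wh a,\wh b$ bounded and supported in $\{|k|<\Lambda\}$, we set
\begin{equation}\label{3.3}
U[a,b](x,z)=\int\Big(\wh a(k)-i(d-2)\frac{\omega_1}{|\omega|^2}\,\wh b(k)\Big)e^{i(k\cdot x+\omega\cdot z)}\,\nu_0(dk,d\omega).
\end{equation}
This function is real. At $z=0$ it equals $a$, and its derivative in $z_1$ equals $b$. When $\wh a,\wh b$ are smooth, it decays with all its derivatives faster than any power of $|x|$, uniformly in $|z|\le1$.

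For $0<\delta\le\frac12$ let $u_i=U[\delta\ov a_i,\ov b_i]$. With $e_1$ the first basis vector of $\IR^{d-2}$, Taylor's formula gives, for $i$ at $v$ and $|y|\le2$,
\begin{equation}\label{3.4}
|u_i(x,\delta ye_1)-\delta(\ov a_i+y\ov b_i)(x)|\le c\,\delta^2w(x-v),\qquad|u_i(x,\delta ye_1)|\le c\,\delta\,w(x-v).
\end{equation}
The $u_i$ fall into finitely many classes of $\IZ^2$-translates. Within a class, the numbers $\langle\mu,u_i\rangle$ are the values on $\IZ^2$ of the Fourier transform of a function of $k$ supported in $\{|k|\le\Lambda\}$. Parseval's identity and the Cauchy--Schwarz inequality yield $\sum_i\langle\mu,u_i\rangle^2\le c\int|\wh\mu|^2d\nu_0$. So there is $c_1$, independent of $\delta$, with
\[
c_1^2\sum_i\langle\mu,u_i\rangle^2\le\tfrac12\Var\langle\mu,F\rangle\quad\mbox{for all $\mu$}.
\]
We can therefore find independent standard normal variables $\xi_i$, jointly Gaussian with $F$, such that $\IE[\xi_iF]=c_1u_i$. On $\{|z|\le1\}$ this gives
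\begin{equation}\label{3.5}
F=g+c_1\sum_i\xi_iu_i ,
\end{equation}
where $g$ is a centered $C^1$ Gaussian field independent of $(\xi_i)$, and $\Var\langle\mu,g\rangle\ge\frac12\Var\langle\mu,F\rangle$. The law of $g$ is invariant under the lattice symmetries. Uniformly in $\delta$, its covariance is bounded by $c(1+|x-x'|)^{-\beta}$, and the supremum of $|\nabla g|$ over a unit cell has a Gaussian tail.

\medskip
We also need a positive Cameron--Martin function. Take a non-zero Schwartz function $\phi\ge0$ with $\wh\phi$ supported in $\{|k|<\Lambda\}$. Let $q$ be a small multiple of $U[\phi*w,0]=U[\phi,0]*w$, where the convolution is in $x$. We have $cw\le\phi*w\le c'w$ and $|U[\phi,0]*w-\phi*w|\le c|z|w$. So there is a constant $\delta_0\in(0,1)$ such that the translates $q_v(x,z)=q(x-v,z)$ satisfy
\begin{equation}\label{3.6}
c\,w(x-v)\le q_v(x,z)\le c'w(x-v)\ \mbox{for $|z|\le\delta_0$},\qquad\langle\mu,q_v\rangle^2\le\tfrac12\Var\langle\mu,F\rangle .
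\end{equation}

The next lemma provides two standard normal variables, $\ve Q(\zeta)$ and $\ve Q(-\zeta)$, whose sum is almost a constant multiple of a random sign.

\begin{lemma}\label{lem3.1}
For $\theta>0$ there is a $1$-Lipschitz function $Q$ with $|Q(t)+Q(-t)-2\theta|\le2\theta^3$ for all $t$, such that $\ve Q(\zeta)$ is standard normal whenever $\ve$ is a uniform sign and $\zeta$ an independent standard normal variable.
\end{lemma}

\begin{proof}
Let $X$ have density $n(x)e^{\theta x}/\cosh(\theta x)=e^{-V(x)}$. The even part of this density is $n$, so $\ve X$ is standard normal. Let $Q$ be the increasing map for which $Q(\zeta)$ has the law of $X$. Since $V''\ge1$, it is $1$-Lipschitz by Caffarelli's contraction theorem \cite{Caf}.

We have $V'(x)=x-\theta+\theta\tanh(\theta x)$. The variable $2\theta-X$ has density $e^{-\wt V}$, where $\wt V'(x)=x-\theta+\theta\tanh(\theta(x-2\theta))$. Thus $|\wt V'-V'|\le2\theta^3$, and
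\[
V'(x-2\theta^3)\le\wt V'(x)\le V'(x+2\theta^3).
\]
By monotonicity of the likelihood ratios, $2\theta-X$ lies stochastically between $X-2\theta^3$ and $X+2\theta^3$. Comparing quantiles gives $|2\theta-Q(-t)-Q(t)|\le2\theta^3$.
\end{proof}

We now let $\xi_i=\ve_iQ(\zeta_i)$ in (\ref{3.5}), where $g$, the uniform signs $\ve_i$ and the standard normal variables $\zeta_i$ are all independent. The constant $\theta$ is chosen in the next proof. We introduce parameters $A\ge1$ and $R\ge c(A)$, with $R$ an integer, and set
\begin{equation}\label{3.7}
\delta=A(\log R)^{-1/2}\le\delta_0/4,\qquad\tau=c_1\theta\delta/48 .
\end{equation}
The {\it sheet} is the graph of $h(x)=\delta y(x)e_1$, with $y$ as in (\ref{3.1}). For $i$ at $v$, let $\wt u_i$ be $u_i$ multiplied by a smooth radial cut-off in $x-v$, with bounded gradient, which equals $1$ on $B(v,R^{1/4})$ and vanishes outside $B(v,2R^{1/4})$. We define
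\begin{equation}\label{3.8}
G(x)=g(x,h(x))+c_1\sum_i\xi_i\,\wt u_i(x,h(x)),\qquad E=c_1\sum_i\xi_i(u_i-\wt u_i),
\end{equation}
so that $F(x,h(x))=G(x)+E(x,h(x))$. The law of $G$ is invariant under the lattice symmetries.

\begin{proposition}\label{prop3.2} $(R\ge c(A))$

\medskip
There is a field $G'$ with the same law as $G$ such that $G+G'\ge24\tau$ on $\IR^2$.
\end{proposition}

\begin{proof}
We replace $g$ by $-g$, reverse $\ve_i$ for all inactive indices, and reverse $\zeta_i$ for all active indices. Whether an index is active depends only on the active signs of lower type, and these do not change. So the active indices and the sheet stay the same. Conditioning type by type, we also see that the transformation preserves the joint law of all variables. Let $G'$ be the field built from the new variables. The contributions of $g$ and of the inactive indices cancel in the sum, and
\[
G(x)+G'(x)=c_1\sum_v\ve_v\big(Q(\zeta_{i(v)})+Q(-\zeta_{i(v)})\big)\,\wt u_{i(v)}(x,h(x)).
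\]
By (\ref{3.1}), (\ref{3.2}), (\ref{3.4}) and Lemma \ref{lem3.1}, this is at least
\[
c_1\delta\,\big[2\theta\big(\tfrac12-\tfrac1{10}-c\,\delta-cR^{-1/4}\big)-c\,\theta^3\big].
\]
For a small enough constant $\theta$ and large $R$, we obtain at least $c_1\theta\delta/2=24\tau$.
\end{proof}

\section{Crossings on the sheet}

In this section we turn Proposition \ref{prop3.2} into very likely crossings of an elongated rectangle, see Proposition \ref{prop4.3}. We first record three properties of $G$, valid for $R\ge c(A)$.

\medskip
The value $G(x)$ involves only the variables $\ve_i,\zeta_i$ at sites within $3R^{1/4}$ of $x$, and given these it is $1$-Lipschitz in $g$. We can thus apply Proposition \ref{prop2.2} and (\ref{2.8}) to $g$ on the sets $D_m\times\{|z|\le1\}$, with $W_m$ the family of variables near $D_m$. This gives:
\begin{equation}\label{4.1}
\parbox{0.87\textwidth}{Let $L_0\ge R^{1/2}$, and attach sets $\cA_m\subseteq C(D_m)$ to $k$ leaves of a tree. If for each $m$ the distance from $G|_{D_m}$ to $\cA_m$ is less than $\tau$ with probability at most $\alpha$, then $\IP[G|_{D_m}\in\cA_m$ for all these $m]\le(4\alpha)^k$.}
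\end{equation}

Let $\cR$ be the event that $|\nabla g|\le c_2\sqrt{\log R}$ on $B(0,10R)\times\{|z|\le1\}$, and that $|Q(\zeta_i)|\le c_2\sqrt{\log R}$ for all indices at sites of $B(0,10R)$. It does not involve the signs. For a suitable $c_2$,
\begin{equation}\label{4.2}
\IP[\cR^c]\le R^{-3},\quad\mbox{and on $\cR$,}\quad|\nabla G|\le c\sqrt{\log R}\ \mbox{in $B(0,5R)$}.
\end{equation}

Finally let $G^i$ be the field obtained by reversing the single sign $\ve_i$, with $i$ at $v$. This reverses $\xi_i$, and changes $h$ only in $B(v,5)$, by at most $4\delta$. On $\cR$, (\ref{3.4}) shows that $|G^i-G|\le c\,\delta\sqrt{\log R}\;w(\cdot-v)$ in $B(0,5R)$. By (\ref{3.6}) and (\ref{3.7}) there is $H=cA$ such that
\begin{equation}\label{4.3}
\mbox{on $\cR$,}\quad|G^i(x)-G(x)|\le Hq_v(x,z),\ \mbox{for $|x|\le5R$ and $|z|\le\delta_0$}.
\end{equation}

For a non-empty family $\cP$ of non-empty compact planar sets we write $T_\cP=\sup_{\Gamma\in\cP}\min_\Gamma G$. We set $r_0=[R^{1/8}]$ and $Y=\IZ^2\cap[0,r_0^2)^2$.

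\begin{proposition}\label{prop4.1} $(R\ge c(A))$

\medskip
If the members of $\cP$ lie in $B(0,3R)$, then for all $u\in\IR$,
\begin{equation}\label{4.4}
\IP[T_\cP>u]^2\;\IP[T_{\cP+j}\le u-\tau\ \mbox{for all $j\in Y$}]\le c\,A^{-2}.
\end{equation}
\end{proposition}

\begin{proof}
Write $T_j=T_{\cP+j}$. Let $\psi$ equal $0$ below $u-\tau$, equal $1$ above $u$, and be affine in between. Set $\Phi=|Y|^{-1}\sum_{j\in Y}\psi(T_j)$. By stationarity $\IE[\Phi]\ge\IP[T_\cP>u]$. In view of Chebyshev's inequality it suffices to show that $\Var(\Phi)\le cA^{-2}$.

By approximation on a fine grid we may assume that $\cP$ is a finite family of finite sets. Then $\Phi$ depends on finitely many signs, and is a Lipschitz function of a finite-dimensional standard Gaussian vector. This vector consists of the relevant $\zeta_i$ and of variables generating the relevant values of $g$. Let $D$ be the gradient in this vector, and $\Delta_i\Phi=\frac12(\Phi|_{\ve_i=1}-\Phi|_{\ve_i=-1})$. Let $P_t$ be the product of the Ornstein--Uhlenbeck semigroup and of the semigroup resampling each sign at rate $1$. Expansion in the Hermite--Walsh basis gives
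\begin{equation}\label{4.5}
\Var(\Phi)=\int_0^\infty e^{-t}\Big(\IE[D\Phi\cdot P_tD\Phi]+\sum_i\IE[\Delta_i\Phi\;P_t\Delta_i\Phi]\Big)dt .
\end{equation}
The Nelson--Bonami inequality $\|P_{t/2}X\|_2\le\|X\|_{1+e^{-t}}$ shows that for $|X|,|X'|\le1$,
\begin{equation}\label{4.6}
\IE[XP_tX']\le\big(\IE|X|\;\IE|X'|\big)^{(1+\vartheta_t)/2},\quad\mbox{where $\vartheta_t=\tanh(t/2)$}.
\end{equation}
Note also that $\int_0^\infty e^{-t}R^{-c\vartheta_t}dt\le c'/\log R$.

\medskip
We start with the Gaussian term. Given all $\ve_i,\zeta_i$, the difference $G(x)-G(x')$ has positive variance for $x\ne x'$. So $T_j=G(S_j)$ for an almost surely unique point $S_j$ of the finite set under consideration, and the law of $S_j-j$ does not depend on $j$. We tile the plane by half-open squares $B$ of side $r_0$, and set $N_B=|Y|^{-1}\sum_j1\{S_j\in B\}$. Then $\sum_BN_B=1$ and $\IE[N_B]\le r_0^{-2}$.

The scalar product of $DG(x)$ and $DG(x')$, evaluated in any two configurations, is at most $c(1+|x-x'|)^{-\beta}$ in absolute value. Indeed $g$ contributes a covariance, and the $\zeta_i$ contribute at most $c\sum_vw(x-v)w(x'-v)$, because $Q$ is $1$-Lipschitz. Writing $B\sim B'$ when the closures of the squares meet, we obtain from (\ref{4.6})
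\[
\IE[D\Phi\cdot P_tD\Phi]\le\frac c{\tau^2}\Big(r_0^{-\beta}+\sum_{B\sim B'}\IE[N_BP_tN_{B'}]\Big)\le\frac{c'}{\tau^2}\big(r_0^{-\beta}+r_0^{-2\vartheta_t}\big).
\]
The Gaussian term thus contributes at most $c/(\tau^2\log R)=c'A^{-2}$ to (\ref{4.5}).

\medskip
We turn to the signs. Let $I_v$ be the derivative at $t=0$ of $\IE[T_0]$ when $g$ is replaced by $g+tq_v$. Then $I_v\ge0$, and $\sum_vI_v\le c$ by (\ref{1.5}), (\ref{3.6}). The corresponding derivative for $T_j$ is $I_{v-j}$. Fix $i$ at $v$, let $T^i_j$ be defined from $G^i$, and let $Z$ be attached to $g$ and $q_v$ as in Lemma \ref{lem1.1}. By (\ref{4.3}), on $\cR$,
\[
(T^i_j-T_j)_+\le\big(T_j(g+Hq_v)-T_j(g)\big)1\{Z\le0\}+\big(T^i_j(g)-T^i_j(g-Hq_v)\big)1\{Z\ge0\}.
\]
Reversing $\ve_i$ preserves the law and the event $\cR$. We apply Lemma \ref{lem1.1} conditionally on all signs and all $\zeta$'s, and find that $\IE[|T^i_j-T_j|;\cR]\le c(A)I_{v-j}$. Hence
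\[
\IE|\Delta_i\Phi|\le R^{-3}+\frac{c(A)}{\tau|Y|}\sum_{j\in Y}I_{v-j}.
\]
At most $cR^2$ signs are relevant. These numbers therefore sum to at most $c(A)/\tau$, and each is at most $R^{-1/4}$. By (\ref{4.6}), the signs contribute at most $c(A)/(\tau\log R)$ to (\ref{4.5}). This tends to $0$ as $R\to\infty$, and the proof is complete.
\end{proof}

Proposition \ref{prop4.1} loses a small translation, so it is of no use for squares. We need a rectangle with some room to spare. Set $\ve_0=\frac16\ell_0^{-10}$. We call a planar curve {\it elongated at scale $s$} if its diameter is at most $s$, and its widths in some pair of orthogonal directions differ by at least $\ve_0s$.

\begin{lemma}\label{lem4.2}
If a curve of diameter $s$ has no subarc which is elongated at scale $s$, then it contains $\ell_0^{10}$ consecutive subarcs of diameter at least $s/20$.
\end{lemma}

\begin{proof}
Let $\gamma$ be the curve. For $0\le j\le\ell_0^{10}$, let $t_j$ be the first time at which $\gamma[0,t]$ has diameter $(\frac12+3j\ve_0)s$. We show that $\gamma[t_j,t_{j+1}]$ has diameter at least $s/20$.

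Let $\Gamma=\gamma[0,t_j]$ and $\Gamma'=\gamma[0,t_{j+1}]$, and let $d'\ge s/2$ be the diameter of $\Gamma'$. We can choose coordinates so that $\gamma(t_{j+1})=(0,0)$ and $(d',0)\in\Gamma'$. The horizontal width of $\Gamma'$ is $d'$, and that of $\Gamma$ is at most $d'-3\ve_0s$. As neither arc is elongated, the height of $\Gamma'$ exceeds $d'-\ve_0s$, and that of $\Gamma$ is below $d'-2\ve_0s$. So a highest or a lowest point of $\Gamma'$, say a highest one, lies on $\gamma[t_j,t_{j+1}]$. All of $\Gamma'$ is within $d'$ of both $(0,0)$ and $(d',0)$, hence has ordinate at least $-\frac{\sqrt3}2d'$. The highest point thus has ordinate at least $(1-\frac{\sqrt3}2)d'-\ve_0s\ge s/20$.
\end{proof}

We say that a rectangle is {\it crossed at level $u$} when it contains a curve in $\{G>u\}$ joining its two short sides.

\begin{proposition}\label{prop4.3} $(R\ge c(A))$

\medskip
There are $s\in[R^{1/2},R]$ and a rectangle $\cal Q$, whose sides are at most $s$ and differ by at least $\ve_0s/4$, with the following property. Each translate of $\cal Q$, and of its rotation ${\cal Q}^\perp$ by $\pi/2$, is crossed at level $9\tau$ with probability at least $1-cA^{-2}$.
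\end{proposition}

\begin{proof}
We use the scales (\ref{2.1}) with $L_0=\lceil R^{1/2}\rceil$, and let $N$ be maximal with $L_N\le R$. Consider the grid of mesh $1/R$ in the square of side $L_N$ centered at $0$, with diagonal steps allowed. By planar duality, either a grid path in $\{G\ge12\tau\}$ joins the left and right sides, or a grid path in $\{G<12\tau\}$ joins the top and bottom. In the second case $G'\ge12\tau$ on the path, by Proposition \ref{prop3.2}. So with probability at least $\frac12$, a self-avoiding grid path in $\{G\ge12\tau\}$ joins two opposite sides. With (\ref{4.2}) it follows that
\begin{equation}\label{4.7}
\parbox{0.87\textwidth}{with probability at least $\frac13$, the set $\{G>11\tau\}\cap B(0,L_N)$ contains a curve of diameter $L_N$ and length at most $R^4$.}
\end{equation}

Call a label $(n,z)$ with $n\ge1$ {\it straight at level $u$} if $\{G>u\}\cap B(z,2L_n)$ contains a curve which is elongated at scale $L_n/10$. We claim that on the event (\ref{4.7}) there is a tree with root $(N,0)$ whose leaves are all straight at level $11\tau$.

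We build it from the root. Each label $(n,z)$ comes with a subarc of our curve, of diameter $L_n$, which meets $B(z,L_n)$. If the label is straight it becomes a leaf. Otherwise we take two subarcs of diameter $L_n/10$, issued from two points at distance $L_n$, and apply Lemma \ref{lem4.2} to each. Since $L_n/200\ge L_{n-1}$, each contains an arc of diameter $L_{n-1}$ whose length is at most $\ell_0^{-10}$ times that of the parent arc. Points of $\IL_{n-1}$ near these two arcs satisfy (\ref{2.2}), and give the children. An arc at level $0$ would have length at most $R^4\ell_0^{-10N}\le c/R$, which is less than its diameter. So the construction stops before level $0$, and the claim is proved.

Suppose that all labels of level between $1$ and $N$ were straight at level $10\tau$ with probability at most $\alpha$. By Lemma \ref{lem2.1} and (\ref{4.1}), the event (\ref{4.7}) would have probability at most $\sum_{k\ge1}c_0^{k-1}(4\alpha)^k<\frac13$. Hence, by stationarity, some label $(n,0)$ with $1\le n\le N$ is straight at level $10\tau$ with probability at least $\alpha$. We set $s=L_n/10$.

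Given an elongated curve, we round its long direction to a multiple of $\ve_0/20$. In the resulting coordinates we round its bounding box to the grid of mesh $\ve_0s/20$, inwards in the long direction and outwards in the other. The curve crosses the resulting rectangle, whose sides differ by at least $\ve_0s/2$. Only $c$ rectangles arise in this way. So one of them, ${\cal Q}_0$, is crossed at level $10\tau$ with probability at least $c'$.

By Proposition \ref{prop4.1}, with probability at least $1-cA^{-2}$, some ${\cal Q}_0+j$ with $j\in Y$ is crossed at level $9\tau$. Let $\cal Q$ be concentric with ${\cal Q}_0$, shorter by $\ve_0s/8$ and wider by $\ve_0s/8$. Since $s\ge R^{1/2}$, a crossing of ${\cal Q}_0+j$ contains a crossing of ${\cal Q}+x$ for every $|x|\le1$. The lattice symmetries give the claim.
\end{proof}

\section{Nets and their gluing}

The sheet depends on auxiliary variables, which have no counterpart on $M$. In this section we derive a statement about $F$ alone, which is stable under small perturbations and allows us to pass from one plane to another.

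\medskip
Let $1\le r\le L/100$, and let $\phi$ be a continuous function on $\{|X|\le5L\}\subseteq\IR^d$. Projections are onto the $x$-plane.
\begin{equation}\label{5.1}
\parbox{0.87\textwidth}{A {\it net at level $u$} is a path-connected subset of $\{\phi>u,\,|x|\le3L,\,|z|\le\delta_0/2\}$ whose projection meets every curve in $B(0,L)$ of diameter at least $r$. It must also contain a loop whose projection winds once around $0$ inside $\{L/4\le|x|\le L/2\}$.}
\end{equation}
\begin{equation}\label{5.2}
\parbox{0.87\textwidth}{A {\it rough net at level $u$} is a path-connected subset of $\{\phi>u,\,|x|\le4L,\,|z|\le\delta_0\}$ whose projection comes within distance $1$ of every such curve.}
\end{equation}
A continuous map which moves points by at most $\delta_0/2$ sends a set with the geometric properties (\ref{5.1}) to one with the geometric properties (\ref{5.2}).

\begin{lemma}\label{lem5.1}
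One can fix $A$ and $R$, hence $\tau$, so that for $c\le r\le L/100$, the field $F$ has a net at level $7\tau$ with probability at least $1-L^2\exp\{-r^{c'}\}$.
\end{lemma}

\begin{proof}
We now use the scales (\ref{2.1}) with $L_0=s$ from Proposition \ref{prop4.3}. To each point of $(\ve_0s/100)\IZ^2$ we attach the translates of $\cal Q$ and ${\cal Q}^\perp$ centered there. A label $(0,x)$ is bad of the first kind if one of the rectangles centered in $B(x,2s)$ is not crossed at level $8\tau$. It is bad of the second kind if $|E|\ge\tau$ somewhere in $B(x,10s)\times\{|z|\le1\}$.

By Proposition \ref{prop4.3}, we can fix $A$ so that (\ref{4.1}) applies to the first kind. The Gaussian field $E$ has covariance bounded by $c(1+|x-x'|)^{-\beta}$. By the rapid decay of the $u_i$, the supremum of $|E|$ over the above set has mean at most $c/R$. So for large $R$, which we now fix, Proposition \ref{prop2.2} applies to the second kind, with $p=1$ and $\tau/2$ in place of $\tau$. If $k$ leaves are bad, at least half of them are bad of the same kind. This has probability at most $2^k(4\alpha)^{k/2}=(250c_0)^{-k}$.

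Let $N$ be maximal with $L_N\le r/400$. By Lemmas \ref{lem2.1} and \ref{lem2.3} i), the set $\cB_N$ meets $B(0,3L)$ with probability at most $cL^2\,250^{-2^N}\le L^2\exp\{-r^{c'}\}$. Assume that it does not.

If the centers of a translate of $\cal Q$ and a translate of ${\cal Q}^\perp$ are within $\ve_0s/8$, their crossings intersect. Along a curve avoiding $\cB_0$, the crossings of the nearby rectangles thus form a path-connected set. This set follows the curve to within $2s$, and $F(x,h(x))>7\tau$ on it.

Consider the horizontal segments $[-2L,2L]\times\{jr/10\}$, with $j\in\IZ$ and $|jr/10|\le3L/2$, and the analogous vertical ones. By Lemma \ref{lem2.3} ii) and the last paragraph, each is followed from end to end, within distance $r/100$, by a curve on which $F(x,h(x))>7\tau$. Every horizontal curve meets every vertical one. Their union meets every curve in $B(0,L)$ of diameter at least $r$, and contains a loop close to the boundary of $[-0.3L,0.3L]^2$. Its lift to the sheet is a net, because $|h|\le2\delta\le\delta_0/2$.
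\end{proof}

From now on $\tau$ is a constant. We write $C_v(m)=B(v,m)\times\{|z|\le\delta_0\}$. For $u>u'$, let ${\rm Two}_v(m,u,u')$ be the event that $\{F>u\}\cap C_v(m)$ contains two curves from $C_v(2)$ to $\{|x-v|=m\}$, which lie in different components of $\{F>u'\}\cap C_v(m)$.

\begin{lemma}\label{lem5.2}
There is $c_3\in(0,1)$ such that $\IP[{\rm Two}_0(m,4\tau,3\tau)]\le m^{-c_3}$ for $m\ge c$.
\end{lemma}

\begin{proof}
Let $C=C_0(m/2)$. On its lateral boundary we choose a $\tau/(2\log m)$-dense set $S$, with $|S|\le c\,m(\log m)^d$. For a continuous function $\phi$ on $C$, call two points of $S$ equivalent when they are equal or joined in $\{\phi>t\}$. Let $n_t(\phi)$ be the number of classes, and
\[
\Phi(\phi)=\int_{3\tau}^{4\tau}\big(|S|-n_t(\phi)\big)\,dt .
\]
This functional is non-decreasing. Adding a constant $a\ge0$ to $\phi$ shifts the range of integration, and increases $\Phi$ by at most $a|S|$. So $\Phi$ is $|S|$-Lipschitz, and $\sum_{v\in\IZ^2}I(\Phi,q_v)\le c|S|$ by (\ref{1.5}), (\ref{3.6}).

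Let $v\in\IZ^2\cap B(0,m/4)$ and $k\ge1$. Assume that ${\rm Two}_v(m,4\tau,3\tau)$ occurs, that $|\nabla F|\le\log m$ on $C$, and that $|F|\le k$ on $C_v(2)$. We stop the two curves on the lateral boundary of $C$, and extend them to points of $S$ within $\{F>\frac72\tau\}$. As $C\subseteq C_v(m)$, these two points are not equivalent for $F$ at any level $t\ge3\tau$. By (\ref{3.6}) there is $H=ck$ such that $F+Hq_v>4\tau$ on $C_v(2)$. The two points are thus equivalent for $F+Hq_v$ at all levels $t\le\frac72\tau$. It follows that $\Phi(F+Hq_v)-\Phi(F)\ge\tau/2$.

We restrict to $\{Z\le k\}$, apply Lemma \ref{lem1.1}, and sum over $v$. By stationarity,
\[
\IP[{\rm Two}_0(m,4\tau,3\tau)]\le c\,e^{ck^2}\,\frac{(\log m)^d}m+c\,e^{-c'k^2}+\frac1m .
\]
We conclude by taking for $k^2$ a small multiple of $\log m$.
\end{proof}

We now set $r=L^{c_3/10}$. Let $\cF(u,u',u'')$ be the set of continuous functions $\phi$ on $\{|X|\le5L\}$ which have no net at level $u$, or have two rough nets at level $u'$ in different components of $\{\phi>u''\}$. Note that
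\begin{equation}\label{5.3}
\mbox{a function at distance less than $\tau$ from $\cF(6\tau,6\tau,\tau)$ belongs to $\cF(7\tau,5\tau,2\tau)$}.
\end{equation}

\begin{proposition}\label{prop5.3}
For $L\ge c$ one has $\IP[F\in\cF(7\tau,5\tau,2\tau)]\le\exp\{-L^{c'}\}$.
\end{proposition}

\begin{proof}
Lemma \ref{lem5.1} takes care of existence. Suppose that two rough nets at level $5\tau$ are not joined in $\{F>2\tau\}$, and let $x\in B(0,L/2)$. The projection of the first net has diameter at least $L$ and meets $B(x,r+1)$. So it contains a curve in $B(x,3r)$ of diameter at least $r$. The projection of the second net comes within distance $1$ of this curve. Both nets thus meet $C_v(2)$ for some $v\in\IZ^2\cap B(x,4r)$, and ${\rm Two}_v(\sqrt L,5\tau,2\tau)$ occurs.

We use this at $k=[L^{\beta/4}]$ points $x_j\in B(0,L/2)$ with mutual distances at least $L^{3/4}$. Let $D_j=C_{x_j}(2\sqrt L)$. Let $\Phi_j$ be the distance from $F|_{D_j}$ to the set of functions realizing ${\rm Two}_v(\sqrt L,5\tau,2\tau)$ for some $v\in\IZ^2\cap B(x_j,4r)$. If $\Phi_j<\tau$, one of the events ${\rm Two}_v(\sqrt L,4\tau,3\tau)$ occurs. By Lemma \ref{lem5.2} this has probability at most $c\,r^2L^{-c_3/2}\le\alpha$. Condition (\ref{2.5}) holds with $p=1$ and $\kappa=c\,kL^{-3\beta/4}$, which tends to $0$. By Proposition \ref{prop2.2}, all the $\Phi_j$ vanish with probability at most $(4\alpha)^k$.
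\end{proof}

\section{Denouement}

We return to the manifold, where distances and volumes now refer to $\dist_\lambda$.

\bigskip\noindent
{\it Proof of Theorem {\rm \ref{theo0.1}}:} We first define the bad labels. Call a frame $e$ {\it good} if $f_{\lambda,e}\notin\cF(6\tau,6\tau,\tau)$. For a function $\phi$ on $\{|X|\le10L\}$, let ${\rm osc}(\phi)$ be the supremum of $|\phi(X)-\phi(X')|$ over $|X-X'|\le1/L$. Let $\cA$ be the closure of the set of continuous $\phi$ such that
\begin{equation}\label{6.1}
\parbox{0.87\textwidth}{${\rm osc}(\phi)>\tau/4$, or $\phi\circ\Theta$ is within $\tau/4$ of $\cF(6\tau,6\tau,\tau)$ for some Euclidean isometry $\Theta$ with $|\Theta(0)|\le2L$.}
\end{equation}
We can choose $L^c$ such isometries so that every other one is within $1/L$ of one of them on $\{|X|\le5L\}$. Suppose that $\phi$ is within $\tau/10$ of $\cA$. Then either ${\rm osc}(\phi)\ge\tau/20$, or by (\ref{5.3}), $\phi\circ\Theta\in\cF(7\tau,5\tau,2\tau)$ for one of the chosen isometries. By Proposition \ref{prop5.3} and the invariance of $F$, the probability that $F$ is within $\tau/10$ of $\cA$ tends to $0$ as $L\to\infty$. This condition defines a closed set. So by (\ref{1.1}), for $L\ge c$ and $\lambda\ge c(L)$,
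\begin{equation}\label{6.2}
\IP[f_{\lambda,e}\ \mbox{is within $\tau/10$ of $\cA$}]\le\alpha^p,\quad\mbox{for every frame $e$}.
\end{equation}
We use the scales (\ref{2.1}) with $L_0=L$. We pick a frame $e_z$ at each $z\in\IL_0$, and call $(0,z)$ bad when $f_{\lambda,e_z}\in\cA$.

For $\lambda\ge c(L)$, the changes of normal coordinates between frames based in $B(z,L)$ are within $1/L$ of isometries on $\{|X|\le5L\}$. Therefore
\begin{equation}\label{6.3}
\mbox{all frames based outside $\cB_0$ are good}.
\end{equation}
For a good frame $e$, all rough nets at level $6\tau$ lie in one component $\Omega(e)$ of $\{f_\lambda>\tau\}$, and there is at least one net. If $e'$ is a good frame close enough to $e$, a net for $e'$ is a rough net for $e$. So $\Omega(e)$ is locally constant on the set of good frames. Moreover it depends only on the first two vectors of $e$, since (\ref{5.1}), (\ref{5.2}) are invariant under orthogonal maps of $z$. Orthonormal pairs in $\IR^d$ form a connected set when $d\ge3$. Hence
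\begin{equation}\label{6.4}
\mbox{$\Omega(e)$ is the same for all frames based on a curve which avoids $\cB_0$}.
\end{equation}

\medskip
Next we bound the size of the bad region. We take $\rho\le\beta$. We may assume that $t$ tends to infinity with $\lambda$, since the statement is otherwise void. Let $N$ be maximal with $L_N\le t^{1/4}$, so that $c(L)\,t^{c}\le2^N\le t^{\beta/8}$, and let $k=[t^{\beta/8}]$.

Consider at most $k$ complete trees, with roots of level at most $N$, which lie in a ball of radius $t/5$ at mutual distances at least $\frac12t^{1/2}$. We check (\ref{2.5}) for $f_\lambda$ on the domains of all their leaves. By (\ref{1.2}), the left-hand side of (\ref{2.5}) can only increase when $K_\lambda$ is replaced by $\wt K_\lambda$. On each single domain $\wt K_\lambda=pK_\lambda+o(1)$. The other terms are controlled by the decay of $\wt K_\lambda$ and (\ref{2.3}). So (\ref{2.5}) holds with the $p$ of (\ref{1.2}) and
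\[
\kappa\le cL^{-\beta}+c\,k\,2^N\,t^{-\beta/2}+o(1)=cL^{-\beta}+o(1).
\]
We now fix $L$ so large that (\ref{6.2}) holds and $\kappa(\log\alpha)^2\le(\tau/10)^2$ for large $\lambda$. Proposition \ref{prop2.2} shows that
\begin{equation}\label{6.5}
\mbox{if these trees have $j$ leaves in total, all are bad with probability at most $(4\alpha)^j$}.
\end{equation}
With a single tree, Lemmas \ref{lem2.1} and \ref{lem2.3} i) give
\begin{equation}\label{6.6}
\IP[\cB_N\ne\emptyset]\le c\,\lambda^d\,2^{-2^N}.
\end{equation}

Let $\cal H$ be the set of points $x$ with $\dist_\lambda(x,\cB_n)\le L_{n+1}$ for some $n<N$. Such a point is within $2L_{n+1}$ of the root of a complete tree of level $n$ with bad leaves, and there are at most $c_0^{2^n}$ candidates for this tree. Let $B$ be a ball of radius $t/10$, and $x_1,\dots,x_k$ points of $B$ at mutual distances at least $t^{1/2}$. By (\ref{6.5}),
\[
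\IP[x_1,\dots,x_k\in{\cal H}]\le\Big(\sum_{n\ge0}(4\alpha c_0)^{2^n}\Big)^k\le100^{-k}.
\]
If $\cal H$ fills more than a quarter of $B$, then $k$ independent uniform points of $B$ all lie in $\cal H$, at mutual distances at least $t^{1/2}$, with probability at least $(\frac14-c\,k\,t^{-d/2})^k\ge5^{-k}$. By Fubini's theorem,
\begin{equation}\label{6.7}
\IP\big[\vol({\cal H}\cap B)>\tfrac14\vol(B)\big]\le20^{-k}.
\end{equation}

We cover $M$ by at most $c\lambda^d$ such balls, with bounded overlap. We apply (\ref{6.6}), (\ref{6.7}) to $f_\lambda$ and to $-f_\lambda$, and denote the resulting sets by $\cB_n^\pm$ and ${\cal H}^\pm$. For small enough $\rho$, with probability at least $1-\lambda^d\exp\{-t^\rho\}$,
\begin{equation}\label{6.8}
\mbox{$\cB_N^\pm=\emptyset$, and $V=M\backslash({\cal H}^+\cup{\cal H}^-)$ fills at least half of each ball of the cover}.
\end{equation}
We work on this event from now on.

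\medskip
We now prove (\ref{0.3}), with $u_0=\tau$. By Lemma \ref{lem2.3} ii), any two points of $V$ are joined by a curve avoiding $\cB_0^+$, and by a curve avoiding $\cB_0^-$. The $L_1$-neighborhood of $V$ avoids both sets. So by (\ref{6.4}) there are components $\Omega^\pm$ of $\{\pm f_\lambda>\tau\}$ which contain the nets of $\pm f_\lambda$ at level $6\tau$, for all frames based in this neighborhood. The oscillation condition in (\ref{6.1}) then shows that
\begin{equation}\label{6.9}
\mbox{for $x\in V$, each of $\Omega^\pm\cap B(x,5L)$ contains a ball of radius $1/(2L)$}.
\end{equation}
By (\ref{6.8}) and a packing argument, a ball $B$ of radius at least $t$ contains $c\,\vol(B)$ disjoint balls $B(x,10L)$ with $x\in V$. This proves (\ref{0.3}). In particular $M$ contains such a disjoint family with at least $c\lambda^d$ members.

\medskip
There remains to prove (\ref{0.4}). The variance of $f_\lambda$ does not vanish, so by parametric transversality $0$ is almost surely a regular value. Consider the graph whose vertices are the nodal domains and whose edges are the components of $\{f_\lambda=0\}$. Its fundamental group is a quotient of that of $M$, so its cycle rank is at most $b_1(M)$. Take a minimal set of edges separating the domains which contain $\Omega^+$ and $\Omega^-$. Both sides of this cut are connected, so it has at most $b_1(M)+1$ edges. Let $\Sigma$ be their union. It splits $M$ into two compact manifolds $M^\pm\supseteq\Omega^\pm$ with common boundary $\Sigma$.

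By (\ref{6.9}) and the relative isoperimetric inequality, $\Sigma$ has area at least $c$ in each ball of our family. Its total area is at least $c\lambda^d$, that is, at least $c\lambda$ in the original metric.

Let now $d=3$. In a ball $B(x,10L)$ of the family we use normal coordinates $X_1,X_2,X_3$. By (\ref{5.1}), $\Omega^+$ contains a loop which goes once around the solid torus
\[
\{L/4\le|(X_1,X_2)|\le L/2,\ |X_3|\le1\}.
\]
Using a frame based at $(3L/8,0,0)$, we see that $\Omega^-$ contains a loop which goes once around
\[
\{L/4-1\le|(X_1-3L/8,X_3)|\le L/2+1,\ |X_2|\le1\}.
\]
These solid tori are disjoint and form a Hopf link. The second loop avoids $M^+$ and bounds a $2$-chain in $B(x,10L)$. Intersection with this chain is a linear form on $H_1(M^+;\IZ/2\IZ)$. It equals $1$ on the first loop, and $0$ on the loops in the other balls of the family. Hence $b_1(M^+)\ge c\lambda^3$. The Mayer--Vietoris sequence gives $b_1(\Sigma)\ge b_1(M^+)-b_1(M)$. This completes the proof of Theorem \ref{theo0.1}. \hfill$\square$

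\begin{remark}\label{rem6.1} ~\rm

\medskip\noindent
1) The simulations suggest that there are exactly two giant nodal domains, and that their volume fractions converge. We prove neither statement. Proposition \ref{prop5.3} only glues components which are dense along a plane. It relies on the positive functions (\ref{3.6}), which for the monochromatic wave cannot stay positive in the whole space.

\medskip\noindent
2) Theorem \ref{theo0.1} holds for every finite-dimensional smooth Gaussian ensemble satisfying (\ref{1.1}) and (\ref{1.2}). One example is the Kostlan ensemble of degree $n$ on the sphere, where $K_\lambda=\cos^n(\dist)$ and $\lambda=\sqrt n$. Another is given by random eigenfunctions of the flat torus, along any sequence of eigenvalues for which the directions of the lattice points equidistribute against Lipschitz functions with an error $O(\lambda^{-c})$. Indeed in that case $K_\lambda=J(\dist_\lambda)+O((1+\dist_\lambda)\lambda^{-c})$, and (\ref{1.2}) holds with $\wt K_\lambda=K_\lambda$ and a small $\beta$. \hfill$\square$
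\end{remark}

\end{document}
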